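\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{explanation}[theorem]{Explanation}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{context}[theorem]{Context}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\rest}{{\restriction}}

\begin{document}

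\title[Completions, free sets and black boxes]
{Zero-dimensional spaces with complicated completions, free sets and black boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every metrizable space has a completion of the same covering dimension.
For the small inductive dimension, Mr\'owka refuted the corresponding
statement using a hypothesis which contradicts CH and has large cardinal
strength. We refute it in ZFC. In fact, for every $k$ there is a
metrizable space with a base of clopen sets all of whose completions
contain the cube $[0,1]^k$. The spaces are built from products of
one-dimensional black boxes on increasing cardinals. The Hilbert cube
cannot be reached in ZFC: the existence of such a space for
$[0,1]^\omega$ is equiconsistent with an $\omega$-Erd\H os cardinal.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
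\medskip

\noindent \S0 \quad Introduction

\S(0A) \quad Completions

\S(0B) \quad Notation and quoted results
\medskip

\noindent \S1 \quad Black Boxes
\begin{enumerate}
\item[{}] [A product of $\omega$ ladder systems on increasing cardinals
retains a weak black box property. We arrange countably many uses of it
along the dyadic rationals.]
\end{enumerate}

\noindent \S2 \quad Building spaces with cubes in every completion
\begin{enumerate}
\item[{}] [One black box puts an arc into every completion, and a product
of $k$ of them puts in a $k$-cube.]
\end{enumerate}

\noindent \S3 \quad The Hilbert cube
\begin{enumerate}
\item[{}] [We show that the Hilbert cube requires the free subset
property, and that this property at $2^{\aleph_0}$ suffices.]
\end{enumerate}

\section{Introduction}

\subsection{Completions}\

A \emph{completion} of a metrizable space $X$ is a completely metrizable
space containing $X$ as a dense subspace. We ask for which compact
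metrizable spaces $K$ the following statement, ``$K$ is unavoidable in
completions'', is a theorem of ZFC:
\begin{enumerate}
\item[$(\UC_K)$] there is a metrizable space $X$ with $\ind X=0$ such that
every completion of $X$ contains a copy of $K$.
\end{enumerate}
Here $\ind X=0$ means that $X$ is non-empty and has a base of clopen sets.

Behind this is the \emph{completion problem for} $\ind$: does every
metrizable space have a completion with the same small inductive
dimension? The answer is yes for separable spaces, and it is yes for all
metrizable spaces if $\ind$ is replaced by $\Ind$ or $\dim$; see
\cite{En95}. Roy \cite{Ro} showed that $\ind$ and $\dim$ can differ on
metrizable spaces, but his space is complete, so it does not decide the
problem. Clearly $\UC_{[0,1]}$ gives a negative answer.

The closest earlier work is Mr\'owka's \cite{Mr97}. He constructed a
metrizable space with $\ind=0$ which has no completion with $\ind=0$,
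provided that a hypothesis $S(\aleph_0)$ holds. The hypothesis concerns
coverings of a countable power of a discrete set of size $2^{\aleph_0}$ by
sets which are small on lines, and it contradicts CH. Dougherty \cite{Do}
proved it consistent relative to a large cardinal, and showed that some
large cardinal is needed. Under the same hypothesis, Mr\'owka \cite{Mr00}
and Kulesza \cite{Ku05} treated the powers of this space, and Kulesza
\cite{Ku01} gave a variant of the construction over any complete separable
space. We know of no published counterexample which avoids this hypothesis.

We settle the problem in ZFC, and in all finite dimensions.

\begin{theorem}\label{A}
1) There is a metrizable space $X$ of weight $\le\aleph_\omega$ with
$\ind X=0$ such that every completion of $X$ contains an arc.

\noindent
2) For every $k\ge1$ there is a metrizable space $X$ with $\ind X=0$ such
that every completion of $X$ contains $[0,1]^k$, and some completion has
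$\ind=k$.

\noindent
3) There is a metrizable space $X$ with $\ind X=0$ such that every
completion of $X$ has $\ind=\infty$.
\end{theorem}

For the Hilbert cube $Q=[0,1]^\omega$, by contrast, a large cardinal is
needed whatever construction is used. Below $\Fr(\lambda)$ is the free
subset property; see Definition \ref{fr}.

\begin{theorem}\label{B}
1) If a space of weight $\le\lambda$ witnesses $\UC_K$ for $K=Q$, or for
any strongly infinite-dimensional compact metrizable $K$, then
$\Fr(\lambda)$ holds.

\noindent
2) $\UC_Q$ has a witness of weight $\le 2^{\aleph_0}$ if and only if
$\Fr(2^{\aleph_0})$ holds.

\noindent
3) $\UC_Q$ is equiconsistent with the existence of a cardinal $\kappa$ such
that $\kappa\to(\omega)^{<\omega}_2$.
\end{theorem}

\begin{discussion}
1) The method comes from Shelah's construction of quite free Abelian
groups with trivial dual \cite{Sh1028}, which continues \cite{Sh883}. A
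$k$-dimensional black box is a family of tuples
$\langle\eta_0,\dots,\eta_{k-1}\rangle$ of sequences. It defeats an
opponent who is shown a small piece of one $\eta_m$ and the whole of each
of the others. Shelah obtains it as a product of one-dimensional black
boxes, on cardinals increasing so fast that each factor can deal with all
members of the earlier factors at once. We use this idea twice, in
\ref{box} and in \ref{product}. We do not need the pcf part of
\cite{Sh1028}.

\noindent
2) The general shape of our spaces is Mr\'owka's. A point is a real number
$t$ together with a sequence of coordinates. The coordinates are
topologized discretely, except that over each point of a countable dense
set one of them is not. So a basic neighbourhood of such a point carries
the kind of information which Shelah's opponent receives, and a completion
plays the role of the opponent.

\noindent
3) Even one arc involves infinitely many coordinates, and in infinite
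dimension only a weak form of the black box survives; see \ref{why}. To
make the weak form suffice, we let the points over which coordinate $m$ is
not discrete \emph{forget} coordinate $m+1$. An arc can then change its
coordinates as it moves, and different tasks can be met by different
members of the black box.
\end{discussion}

\subsection{Notation and quoted results}\

\begin{notation}\label{cone}
1) $I=[0,1]$. We give ${}^\omega\lambda$ the product of the discrete
topologies, with the usual complete metric bounded by $1$.

\noindent
2) Let $(M,\rho)$ be a non-empty complete metric space with $\rho\le1$.
Then $\Cone(M)$ consists of the pairs $[r,e]$ with $r\in I$, $e\in M$, all
pairs with $r=0$ being identified to one vertex. It is complete in the
metric
\[
|r-r'|+\min\{r,r'\}\,\rho(e,e').
\]
We have $[r_i,e_i]\to[r,e]$ iff $r_i\to r$ and either $r=0$ or $e_i\to e$.
The symbol $[0,e]$ denotes the vertex even when $e$ is undefined or is not
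in $M$.
\end{notation}

The following can be found in \cite{En89} and \cite{En95}.

\begin{fact}\label{top}
1) (Lavrentieff) A homeomorphism between subspaces of two completely
metrizable spaces extends to a homeomorphism between $G_\delta$ subsets of
these spaces.

\noindent
2) A $G_\delta$ subset of a completely metrizable space is completely
metrizable. Every metrizable space has a $\sigma$-discrete base.

\noindent
3) For metrizable spaces, $\ind$ is monotone, $\ind\le\dim$, and
$\ind I^k=k$. A subspace of a countable product of discrete spaces has
$\dim\le0$, and so does a metrizable space which is a countable union of
closed sets with $\dim\le0$. A metrizable union of two subspaces with
$\dim\le0$ has $\dim\le1$. Also $\dim(Y\times Y')\le\dim Y+\dim Y'$ for
non-empty metrizable $Y,Y'$.
\end{fact}

\begin{definition}\label{fr}
For an infinite cardinal $\lambda$, $\Fr(\lambda)$ says that for every
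$F:[\lambda]^{<\aleph_0}\to[\lambda]^{\le\aleph_0}$ there is an infinite
$S\subseteq\lambda$ which is \emph{free}, that is, $\xi\notin F(u)$
whenever $u\subseteq S$ is finite and $\xi\in S\setminus u$.
\end{definition}

\begin{fact}[\cite{De}, \cite{DP}]\label{erdos}
If $\kappa\to(\omega)^{<\omega}_2$ then $\Fr(\kappa)$. If $V=L$ then the
converse holds as well.
\end{fact}

\section{Black Boxes}

The goal of this section is Theorem \ref{thread}. Our one-dimensional
black box is a ladder system. Its use as a metric space, and Claim
\ref{ladder}, are classical; they go back to Stone \cite{St} and Pol
\cite{Po}.

\begin{definition}
Let $\lambda$ be regular and uncountable. For each $\delta<\lambda$ of
cofinality $\aleph_0$ fix an increasing $\eta_\delta\in{}^\omega\lambda$
with supremum $\delta$.

\noindent
1) $A(\lambda)$ is the set of all these $\eta_\delta$.

\noindent
2) $J(\lambda)$ is the family of $N\subseteq A(\lambda)$ such that
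$\{\delta:\eta_\delta\in N\}$ is non-stationary. It is a proper
$\lambda$-complete ideal on a set of cardinality $\lambda$.
\end{definition}

\begin{claim}\label{ladder}
If $N\subseteq A(\lambda)$ is closed in ${}^\omega\lambda$, then
$N\in J(\lambda)$.
\end{claim}

\begin{proof}
Assume not. Let $T$ be the tree of those $u\in{}^{<\omega}\lambda$ for
which $S_u=\{\delta:u\subseteq\eta_\delta\in N\}$ is stationary. The empty
sequence is in $T$. As $N$ is closed, every infinite branch of $T$ is in
$N$.
\begin{enumerate}
\item[$(*)$] If $u\in T$ and $\gamma<\lambda$, then $u$ has a proper
extension $v(u,\gamma)\in T$ whose last entry is above $\gamma$.
\end{enumerate}
[Why? For $\delta\in S_u$ above $\gamma$, choose an initial segment of
$\eta_\delta$ which is longer than $u$ and ends above $\gamma$. It is a
finite sequence of ordinals below $\delta$, so by Fodor's lemma the choice
is constant on a stationary set.]

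By $(*)$ the tree $T$ is uncountable, so it has two incomparable nodes
$u_0,u_1$. Choose $\delta<\lambda$ of cofinality $\aleph_0$, above their
entries, such that $v(u,\gamma)\in{}^{<\omega}\delta$ whenever
$u\in T\cap{}^{<\omega}\delta$ and $\gamma<\delta$. Iterating $(*)$, extend
$u_0$ and $u_1$ to branches of $T$ with supremum $\delta$. These are two
different members of $A(\lambda)$ with the same supremum, a contradiction.
\end{proof}

\begin{context}\label{ctx}
Let $\bar\lambda=\langle\lambda_n:n<\omega\rangle$ be a strictly increasing
sequence of regular uncountable cardinals. Put $E_n={}^\omega\lambda_n$,
$A_n=A(\lambda_n)$, $J_n=J(\lambda_n)$ and $\Lambda=\prod_{n<\omega}A_n$.
\end{context}

\begin{definition}
1) $R\subseteq\Lambda$ is \emph{thin in direction $m$} when for every
$y\in\Lambda$ the set $\{a\in A_m:y[m\mapsto a]\in R\}$ is in $J_m$. Here
$y[m\mapsto a]$ is $y$ with its $m$-th coordinate replaced by $a$.

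\noindent
2) A \emph{large box} is a set $B=\prod_nB_n\subseteq\Lambda$ with
$A_n\setminus B_n\in J_n$ for every $n$.
\end{definition}

\begin{claim}\label{box}
If (A) then (B), where:
\begin{enumerate}
\item[(A)] for each $m<\omega$ the set $R_m\subseteq\Lambda$ is thin in
direction $m$;
\item[(B)] there is a large box $B$ such that for every $m$, every
$w\in\prod_{n\le m}B_n$ has an extension in $B\setminus R_m$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix $m$. Call $w\in\prod_{n\le m}A_n$ \emph{bad} when there is a large box
$C^w$ such that $w\cup b\in R_m$ for every $b\in\prod_{n>m}C^w_n$. Let
$N_m=\{w(m):w\in\prod_{n\le m}A_n\text{ is bad}\}$.
\begin{enumerate}
\item[$(*)$] $N_m\in J_m$.
\end{enumerate}
[Why? There are at most $\lambda_m$ bad sequences $w$, and for $n>m$ the
ideal $J_n$ is proper and $\lambda_m^+$-complete. So a single $b$ belongs
to $\prod_{n>m}C^w_n$ for all of them. For $u\in\prod_{n<m}A_n$ we get
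\[
\{a:u{}^\frown\langle a\rangle\text{ is bad}\}\subseteq
\{a:(u{}^\frown\langle a\rangle)\cup b\in R_m\}\in J_m .
\]
There are fewer than $\lambda_m$ such $u$, and $J_m$ is
$\lambda_m$-complete.]

So $B=\prod_m(A_m\setminus N_m)$ is a large box. If $w\in\prod_{n\le m}B_n$
then $w$ is not bad. In particular $B$ cannot serve as $C^w$, and this is
what (B) asserts.
\end{proof}

\begin{explanation}\label{why}
With finitely many coordinates one could find a single point outside all
the $R_m$, by choosing its coordinates from the last to the first. With
$\omega$ coordinates this is impossible. Indeed, choose a representative
$y^*$ of the class of each $y\in\Lambda$ modulo finite changes. The sets
$R_m=\{y:y(m)=y^*(m)\}$ cover $\Lambda$, though $R_m$ meets each line in
direction $m$ in one point. So we shall use many points of $\Lambda$, which
agree with each other in the following pattern.
\end{explanation}

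\begin{definition}\label{levels}
1) Let $L_{-1}=\emptyset$ and $L_0=\{0,1\}$. For $n\ge1$ let $L_n$ be the
set of odd multiples of $2^{-n}$ in $I$. Let $D=\bigcup_nL_n$.

\noindent
2) The \emph{level} $\ell(t)$ of $t\in I$ is $n$ if $t\in L_n$, and is
$\infty$ if $t\notin D$.

\noindent
3) Let $d(t)=\{n<\omega:t\notin L_{n-1}\}$. So
$d(t)=\omega\setminus\{\ell(t)+1\}$ for $t\in D$, and $d(t)=\omega$
otherwise.

\noindent
4) A \emph{thread} is a family $\langle x_t:t\in I\rangle$ such that
$x_t\in\prod_{n\in d(t)}A_n$ and, for each $n$, the function
$t\mapsto x_t(n)$ is locally constant on its domain $I\setminus L_{n-1}$.
\end{definition}

\begin{theorem}\label{thread}
If (A) then (B), where:
\begin{enumerate}
\item[(A)] for each $m<\omega$ the set $R_m\subseteq\Lambda$ is thin in
direction $m$;
\item[(B)] there is a thread such that, for all $m<\omega$ and $q\in L_m$,
the function $x_q$ has an extension in $\Lambda\setminus R_m$.
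\end{enumerate}
\end{theorem}

\begin{proof}
Let $B$ be given by \ref{box}, and fix $a_0\in B_0$ and $a_1\in B_1$.

Let $n\ge2$. The points of level $\le n-2$ are the even multiples of
$2^{1-n}$ in $I$, and $L_{n-1}$ consists of the odd multiples. So for
$t\in I\setminus L_{n-1}$ there is exactly one point $p_n(t)$ of level
$\le n-2$ with $|t-p_n(t)|<2^{1-n}$, and the function $p_n$ is locally
constant. Hence any choice of $y_q\in B$ for $q\in D$ defines a thread by
\begin{enumerate}
\item[$(*)$] for $n\in d(t)$: $x_t(n)=a_n$ if $n<2$, and
$x_t(n)=y_{p_n(t)}(n)$ if $n\ge2$.
\end{enumerate}

We choose $y_q$ by induction on $\ell(q)$. Let $q\in L_m$, so that
$\{0,\dots,m\}\subseteq d(q)$. By $(*)$, the sequence $w=x_q\rest(m+1)$
depends only on $a_0,a_1$ and the $y_p$ with $\ell(p)\le m-2$. So it is
already determined, and it lies in $\prod_{n\le m}B_n$. Let
$y_q\in B\setminus R_m$ extend $w$.

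Now $x_q(n)=y_q(n)$ for $n\le m$ by this choice, and for $n\ge m+2$ because
$p_n(q)=q$. As $m+1\notin d(q)$, the function $y_q$ extends $x_q$.
\end{proof}

\section{Building spaces with cubes in every completion}

We remain in Context \ref{ctx}. We define a complete space $Z$ in which
every thread is an arc. Then we remove from $Z$ enough points to obtain a
base of clopen sets.

\begin{definition}\label{space}
1) $Z=Z(\bar\lambda)$ is the set of pairs $(t,x)$ such that:
\begin{enumerate}
\item[(a)] $t\in I$ and $x\in\prod_{n\in d(t)}E_n$;
\item[(b)] $x(n)\in A_n$ for every $n\in d(t)$ other than $\ell(t)$.
\end{enumerate}
Let $\pi(t,x)=t$.

\noindent
2) $X=X(\bar\lambda)$ is the set of $(t,x)\in Z$ such that either
$t\notin D$, or $t\in D$ and $x(\ell(t))\notin A_{\ell(t)}$.
\end{definition}

\begin{claim}\label{conv}
$Z$ has a completely metrizable topology of weight $\le\sup_n\lambda_n$ in
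which $(t_i,x_i)\to(t,x)$ if and only if:
\begin{enumerate}
\item[(a)] $t_i\to t$;
\item[(b)] for each $n\in d(t)\setminus\{\ell(t)\}$, we have $x_i(n)=x(n)$
for all large $i$;
\item[(c)] if $t\in D$, then $x_i(\ell(t))\to x(\ell(t))$ in $E_{\ell(t)}$.
\end{enumerate}
\end{claim}

Note that if (a) holds and $n\in d(t)$, then $n\in d(t_i)$ for all large
$i$.

\begin{proof}
Let $f_n(t)=\dist(t,L_{n-1})$, with $f_0=1$, and let
$g_n(t)=\dist(t,L_{n-1}\cup L_n)$. So $f_n(t)>0$ iff $n\in d(t)$, and
$g_n(t)>0$ iff $n\in d(t)\setminus\{\ell(t)\}$. Give $A_n$ the discrete
metric, and define
\[
\Phi:Z\to I\times\prod_n\bigl(\Cone(E_n)\times\Cone(A_n)\bigr)
\]
by
\[
\Phi(t,x)=\bigl(t,\langle([f_n(t),x(n)],[g_n(t),x(n)]):n<\omega\rangle\bigr).
\]
The target is completely metrizable, of weight $\sup_n\lambda_n$, and
$\Phi$ is one-to-one. Give $Z$ the topology which makes $\Phi$ an
embedding. By \ref{cone}(2), convergence is as stated.

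It remains to see that the range is closed. Suppose $\Phi(t_i,x_i)$
converges, and let $t=\lim t_i$. For $n\in d(t)$ we have $f_n(t)>0$, so
$x_i(n)$ converges in $E_n$ to some $x(n)$. If also $n\ne\ell(t)$ then
$g_n(t)>0$, so $x_i(n)$ is eventually a fixed member of $A_n$, which must
be $x(n)$. Thus $(t,x)\in Z$, and the limit is $\Phi(t,x)$.
\end{proof}

\begin{claim}\label{zero}
1) $\ind X=0$.

\noindent
2) $\dim Z\le1$.
\end{claim}

\begin{proof}
1) Clearly $X\ne\emptyset$. Fix $(t,x)\in X$ and $k\ge1$, with
$k\ge\ell(t)+2$ if $t\in D$. Remove from $I$ all points of level $\le k$
other than $t$, and let $I_k$ be the component of $t$ in what remains. Let
$u_k=\{n\le k:n\in d(t),\ n\ne\ell(t)\}$. Let $U_k$ be the set of
$(s,y)\in Z$ such that:
\begin{enumerate}
\item[$\bullet_1$] $s\in I_k$;
\item[$\bullet_2$] $y(n)=x(n)$ for $n\in u_k$;
\item[$\bullet_3$] if $t\in D$, then $y(\ell(t))\rest k=x(\ell(t))\rest k$.
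\end{enumerate}
Each $s\in I_k$ is equal to $t$ or has level $>k$. So by \ref{conv}, the
functions of $(s,y)$ which appear in $\bullet_2$ and $\bullet_3$ are
defined and locally constant on the open set $\pi^{-1}[I_k]$. Hence $U_k$
is open, and is relatively closed in $\pi^{-1}[I_k]$. Again by \ref{conv},
every sequence of points $z_k\in U_k$ converges to $(t,x)$. So the sets
$U_k$ form a neighbourhood base at $(t,x)$, and it suffices to prove:
\begin{enumerate}
\item[$(*)$] the boundary of $U_k$ in $Z$ is disjoint from $X$.
\end{enumerate}
[Why? Let $(s_i,y_i)\in U_k$ converge to $(s,y)\notin U_k$. Then
$s\in\overline{I_k}\setminus I_k$, so $m=\ell(s)\le k$. If $t\notin D$ then
$u_k=\{0,\dots,k\}$. If $t\in D$ then $s=t\pm2^{-k}$, so
$m=k\ge\ell(t)+2$. In both cases $m\in u_k$. Therefore
$y(m)=\lim y_i(m)=x(m)\in A_m$, and $(s,y)\notin X$.]

\noindent
2) For $q\in D$ the closed set $\pi^{-1}\{q\}$ is homeomorphic to a
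countable product of discrete spaces. So $\dim\pi^{-1}[D]\le0$. The rest of
$Z$ is homeomorphic to $(I\setminus D)\times\prod_nA_n$ with each $A_n$
discrete, and $I\setminus D$ embeds in ${}^\omega2$. Now use \ref{top}(3).
\end{proof}

\begin{theorem}\label{arc}
If $G$ is the intersection of fewer than $\lambda_0$ open subsets of $Z$,
and $X\subseteq G$, then $G$ contains an arc.
\end{theorem}

\begin{proof}
Write $G=\bigcap\mathcal O$, where $\mathcal O$ consists of fewer than
$\lambda_0$ open sets. Let
\[
R_m=\{y\in\Lambda:(q,y\rest d(q))\notin G\text{ for some }q\in L_m\}.
\]
\begin{enumerate}
\item[$(*)$] $R_m$ is thin in direction $m$.
\end{enumerate}
[Why? Fix $y\in\Lambda$. For $q\in L_m$ define $h_q:E_m\to Z$ by
$h_q(e)=(q,y[m\mapsto e]\rest d(q))$. It is continuous, and it maps
$E_m\setminus A_m$ into $X$. So for $O\in\mathcal O$ the set
$h_q^{-1}[Z\setminus O]$ is closed in $E_m$ and is included in $A_m$. By
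\ref{ladder} it is in $J_m$. The set $\{a\in A_m:y[m\mapsto a]\in R_m\}$ is
the union of these sets, and there are fewer than $\lambda_0\le\lambda_m$
of them.]

Let $\langle x_t:t\in I\rangle$ be a thread as in \ref{thread}, and put
$\sigma(t)=(t,x_t)$. By \ref{levels}(4) and \ref{conv}, the map
$\sigma:I\to Z$ is continuous, and it is clearly one-to-one. If $t\notin D$
then $\sigma(t)\in X\subseteq G$. If $q\in L_m$ then $x_q=y\rest d(q)$ for
some $y\in\Lambda\setminus R_m$, so $\sigma(q)\in G$ too.
\end{proof}

For one arc, countably many open sets would be enough in \ref{arc}. We
need the larger number in order to multiply.

\begin{definition}
A pair $(P,P')$ \emph{traps} a compact space $K$ when:
\begin{enumerate}
\item[(a)] $P'$ is completely metrizable, $P\subseteq P'$ and $\ind P=0$;
\item[(b)] every $G_\delta$ subset of $P'$ which includes $P$ contains a
copy of $K$.
\end{enumerate}
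\end{definition}

\begin{observation}\label{lav}
If $(P,P')$ traps $K$, then every completion of $P$ contains a copy of $K$.
\end{observation}

\begin{proof}
Let $Y$ be a completion. By \ref{top}(1), applied to the identity of $P$,
some $G_\delta$ subset of $P'$ which includes $P$ embeds in $Y$.
\end{proof}

\begin{claim}\label{product}
1) If $(P,P')$ traps $K$ and $|P|<\lambda_0$, then
$(P\times X(\bar\lambda),P'\times Z(\bar\lambda))$ traps $K\times I$.

\noindent
2) If $(P_i,P_i')$ traps $K_i\ne\emptyset$ for each $i<\omega$, then some
pair traps the one-point compactification of the disjoint sum of the $K_i$.
\end{claim}

\begin{proof}
1) Clause (a) follows from \ref{conv} and \ref{zero}(1), as a product of
clopen sets is clopen. Let $G=\bigcap_{i<\omega}O_i$ include $P\times X$,
each $O_i$ being open in $P'\times Z$. For $p\in P$ and $i<\omega$, the set
$\{z\in Z:(p,z)\in O_i\}$ is open and includes $X$. There are fewer than
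$\lambda_0$ such sets. So by \ref{arc} there is one arc $C\subseteq Z$ with
$P\times C\subseteq G$.

As $C$ is compact, $O_i'=\{p\in P':\{p\}\times C\subseteq O_i\}$ is open in
$P'$. It includes $P$. Hence $\bigcap_iO_i'$ contains a copy $K'$ of $K$,
and $K'\times C\subseteq G$.

\noindent
2) Let $M$ be the disjoint sum of the $P_i'$, with a complete metric
bounded by $1$. Let $P'$ be the closed subspace of $\Cone(M)$ consisting of
the vertex and the points $[2^{-i},p]$ with $p\in P_i'$. Define
$P\subseteq P'$ in the same way from the $P_i$. The summands are clopen in
$P'$ and converge to the vertex, so $\ind P=0$. A $G_\delta$ set including
$P$ contains a copy of $K_i$ in the $i$-th summand, for each $i$. These
copies and the vertex form the required compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
1) Take $\lambda_n=\aleph_{n+1}$. By \ref{conv}, \ref{zero}(1) and
\ref{arc}, the pair $(X,Z)$ traps $I$ and $Z$ has weight
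$\le\aleph_\omega$. Now apply \ref{lav}.

\noindent
2) Let $P_0=P_0'$ be a single point. Given $(P_j,P_j')$, choose
$\bar\lambda^j$ with $\lambda^j_0>|P_j|$, and let
\[
P_{j+1}=P_j\times X(\bar\lambda^j),\qquad
P_{j+1}'=P_j'\times Z(\bar\lambda^j).
\]
By \ref{product}(1), the pair $(P_k,P_k')$ traps $I^k$. So every completion
of $P_k$ contains $I^k$ and has $\ind\ge k$. The closure of $P_k$ in $P_k'$
is a completion, and by \ref{zero}(2) and \ref{top}(3) it has $\ind\le k$.

\noindent
3) Apply \ref{product}(2) to the pairs $(P_k,P_k')$, and use \ref{lav}.
\end{proof}

Claim \ref{product} also reaches many infinite-dimensional compact spaces.
Recall Smirnov's compacta $S_\alpha$ for $\alpha<\omega_1$: $S_0$ is a
point, $S_{\alpha+1}=S_\alpha\times I$, and for limit $\delta$ the space
$S_\delta$ is the one-point compactification of the sum of the $S_\alpha$
with $\alpha<\delta$. Induction on $\alpha$ gives:

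\begin{conclusion}\label{smirnov}
$\UC_{S_\alpha}$ holds for every $\alpha<\omega_1$.
\end{conclusion}

\section{The Hilbert cube}

In \ref{product} the arc in the last factor is chosen first, so the proof
does not extend to infinite products. In \S(3A) we show that no other ZFC
proof can reach $Q$. In \S(3B) we find the exact consistency strength.

\subsection{Completions without the Hilbert cube}\

\begin{definition}
A compact metrizable space $K$ is \emph{strongly infinite-dimensional} when
it has pairs $(C_i^-,C_i^+)$ of disjoint closed sets, $i<\omega$, such that
every admissible sequence has a common zero. Here
$\langle f_i:i<\omega\rangle$ is \emph{admissible} when each
$f_i:K\to[-1,1]$ is continuous, is $-1$ on $C_i^-$ and is $1$ on $C_i^+$.
\end{definition}

The Hilbert cube with its pairs of opposite faces is the standard example
\cite{En95}. The next two claims are known, and we prove them in the form
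we need. The first is the Cantor manifold theorem for these spaces, which
goes back to Sklyarenko. The second uses a minimization argument familiar
from work on free sets; compare \cite{Ko}.

\begin{claim}\label{cantor}
Every strongly infinite-dimensional compact metrizable $K$ has a closed
subset $K'$, with more than one point, such that: if $K'=F_1\cup F_2$ where
$F_1,F_2$ are proper closed subsets of $K'$, then $F_1\cap F_2$ is strongly
infinite-dimensional.
\end{claim}

\begin{proof}
Fix witnessing pairs. Call a closed subset of $K$ essential when every
admissible sequence has a common zero in it. By compactness and Zorn's
lemma there is a minimal essential set $K'$. It has more than one point,
since $f_0$ can be chosen non-zero at any given point.

Let $F_1,F_2$ be as stated. By minimality and compactness, there are $n$
and admissible sequences $\langle f^1_i\rangle,\langle f^2_i\rangle$ such
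that the functions $f^\iota_i$ with $i<n$ have no common zero in $F_\iota$,
for $\iota=1,2$.

Suppose $F_1\cap F_2$ is not strongly infinite-dimensional. Apply this to
the traces of the pairs with $i\ge n$, and use Tietze's theorem. We get
continuous $f_i:K\to[-1,1]$ for $i\ge n$, equal to $\pm1$ on $C_i^\pm$,
whose common zero set $N$ misses $F_1\cap F_2$. Take a continuous
$\varphi:K\to I$ which is $1$ on $N\cap F_1$ and $0$ on $N\cap F_2$. For
$i<n$ put $f_i=\varphi f^1_i+(1-\varphi)f^2_i$. Then
$\langle f_i:i<\omega\rangle$ is admissible and has no common zero in $K'$,
a contradiction.
\end{proof}

\begin{claim}\label{forward}
If $\Fr(\lambda)$ fails, then there is
$F:[\lambda]^{<\aleph_0}\to[\lambda]^{\le\aleph_0}$ such that for every
sequence $\langle\zeta_i:i<\omega\rangle$ in $\lambda$ there are $i<r$ with
$\zeta_i\in F(\{\zeta_{i+1},\dots,\zeta_r\})$.
\end{claim}

\begin{proof}
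Let $F_0$ have no infinite free set. Expand $(\lambda,<)$ to a structure
with Skolem functions, in a countable language, so that the Skolem hull
$F(u)$ of each finite set $u$ includes $F_0(u)$.

Suppose $\langle\zeta_i:i<\omega\rangle$ is a counterexample for $F$. Let
$M_i$ be the hull of $\{\zeta_j:j\ge i\}$, so that
$\zeta_i\in M_i\setminus M_{i+1}$. The ordinals
$\gamma_i=\min(M_i\setminus M_{i+1})$ are pairwise distinct, so they
increase along some infinite $S\subseteq\omega$.

The set $\{\gamma_i:i\in S\}$ is not free for $F_0$. So for some $i\in S$
and some term $\tau$ we have $\gamma_i=\tau(\bar\alpha,\bar\beta)$, where
$\bar\alpha$ lists earlier members of this set and $\bar\beta$ lists later
ones. The entries of $\bar\alpha$ are below $\gamma_i$, and those of
$\bar\beta$ are in $M_{i+1}$. As $M_i$ is an elementary substructure, there
is $\bar\alpha'$ from $M_i\cap\gamma_i$ with
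$\gamma_i=\tau(\bar\alpha',\bar\beta)$. But
$M_i\cap\gamma_i\subseteq M_{i+1}$. Hence $\gamma_i\in M_{i+1}$, a
contradiction.
\end{proof}

\begin{theorem}\label{nocube}
If (A) then (B), where:
\begin{enumerate}
\item[(A)] $X$ is metrizable of weight $\le\lambda$, $\ind X=0$, and
$\Fr(\lambda)$ fails;
\item[(B)] $X$ has a completion with no strongly infinite-dimensional
compact subspace.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y$ be a complete metric space in which $X$ is dense. Closures and
boundaries are taken in $Y$. If $U$ is clopen in $X$, then the open set
$V=Y\setminus\overline{X\setminus U}$ satisfies
$U\subseteq V\subseteq\overline U$, and its boundary misses $X$. As $X$ has
weight $\le\lambda$, we can therefore choose open sets $V_\xi\subseteq Y$
for $\xi<\lambda$ such that:
\begin{enumerate}
\item[$(*)_1$] $\partial V_\xi\cap X=\emptyset$, and for each $k$ the open
set $W_k=\bigcup\{V_\xi:\diam V_\xi<2^{-k}\}$ includes $X$.
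\end{enumerate}
Let $\mathcal B=\bigcup_j\mathcal B_j$ be a base of $Y$ with each
$\mathcal B_j$ discrete. For $B\in\mathcal B$ let $\xi_k(B)$ be the least
$\xi$ such that $B\subseteq V_\xi$ and $\diam V_\xi<2^{-k}$, if there is
one. Let $F$ be as in \ref{forward}. Let $T$ be the union of all the sets
\[
\partial V_\zeta\cap B_1\cap\dots\cap B_r,
\]
where $r\ge1$, $B_1,\dots,B_r\in\mathcal B$, and
$\zeta\in F(\{\xi_{k_1}(B_1),\dots,\xi_{k_r}(B_r)\})$ for some
$k_1,\dots,k_r$ for which these ordinals are defined.
\begin{enumerate}
\item[$(*)_2$] $G=\bigcap_kW_k\setminus T$ is a completion of $X$.
\end{enumerate}
[Why? It includes $X$ by $(*)_1$, so it suffices to see that $T$ is an
$F_\sigma$ set. For fixed $B_1,\dots,B_r$ only countably many $\zeta$
occur, so they contribute an $F_\sigma$ subset of $B_1\cap\dots\cap B_r$.
As $(B_1,\dots,B_r)$ ranges over
$\mathcal B_{j_1}\times\dots\times\mathcal B_{j_r}$, these intersections
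form a discrete family. A discrete union of $F_\sigma$ sets is $F_\sigma$,
and there are countably many tuples $(j_1,\dots,j_r)$.]

Toward a contradiction, suppose $G$ has a strongly infinite-dimensional
compact subspace. Let $K_0$ be a subset of it as in \ref{cantor}. Given
$K_i\subseteq G$ with the property in \ref{cantor}, choose $k_i$ with
$2^{-k_i}<\diam K_i$. Let $\zeta_i$ be the least ordinal such that
$V_{\zeta_i}$ meets $K_i$ and has diameter $<2^{-k_i}$. It exists because
$K_i\subseteq W_{k_i}$. The sets $\overline{K_i\cap V_{\zeta_i}}$ and
$K_i\setminus V_{\zeta_i}$ are proper closed subsets of $K_i$ which cover
it. So their intersection is strongly infinite-dimensional, and we apply
\ref{cantor} to it to get $K_{i+1}$. Thus
\begin{enumerate}
\item[$(*)_3$] $K_{i+1}\subseteq\overline{K_i\cap V_{\zeta_i}}$ and
$K_{i+1}\subseteq\partial V_{\zeta_i}$.
\end{enumerate}
Let $O_i=\bigcup\{B\in\mathcal B:\xi_{k_i}(B)=\zeta_i\}$, an open set.
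\begin{enumerate}
\item[$(*)_4$] $K_i\cap V_{\zeta_i}\subseteq O_i$.
\end{enumerate}
[Why? Given $y\in K_i\cap V_{\zeta_i}$, choose $B\in\mathcal B$ with
$y\in B\subseteq V_{\zeta_i}$. Then $\xi=\xi_{k_i}(B)$ is defined and is
$\le\zeta_i$. As $V_\xi$ meets $K_i$, the minimality of $\zeta_i$ gives
$\xi=\zeta_i$.]
\begin{enumerate}
\item[$(*)_5$] If $i\le r$ then $K_i\cap O_i\cap\dots\cap O_r\ne\emptyset$.
\end{enumerate}
[Why? Use downward induction on $i$. For $i=r$ use $(*)_4$. If the open set
$O_{i+1}\cap\dots\cap O_r$ meets $K_{i+1}$, then by $(*)_3$ it meets
$K_i\cap V_{\zeta_i}$, which is included in $K_i\cap O_i$.]

By the choice of $F$, there are $i<r$ with
$\zeta_i\in F(\{\zeta_{i+1},\dots,\zeta_r\})$. By $(*)_5$ there is
$y\in K_{i+1}\cap O_{i+1}\cap\dots\cap O_r$. For $i<j\le r$ choose
$B_j\in\mathcal B$ containing $y$ with $\xi_{k_j}(B_j)=\zeta_j$. By
$(*)_3$,
\[
y\in\partial V_{\zeta_i}\cap B_{i+1}\cap\dots\cap B_r\subseteq T .
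\]
This contradicts $y\in G$.
\end{proof}

\subsection{The Equiconsistency}\

The space in the next proof follows the pattern of Mr\'owka \cite{Mr97}
and Kulesza \cite{Ku01}; no coordinate is forgotten. We analyse the closed
subsets of its remainder directly, so that a free set is all we need.

\begin{theorem}\label{cube}
If $\Fr(2^{\aleph_0})$ holds, then some pair $(X,Z)$, with $Z$ of weight
$\le2^{\aleph_0}$, traps $Q$.
\end{theorem}

\begin{proof}
Let $C={}^\omega2$.
\begin{enumerate}
\item[$(*)_1$] There is $A\subseteq C$ of cardinality $2^{\aleph_0}$ such
that $C\ne\bigcup_{h\in H}h^{-1}[A]$ for every countable family $H$ of
continuous one-to-one maps from clopen subsets of $C$ into $C$.
\end{enumerate}
[Why? List these families as $H_\alpha$ for $\alpha<2^{\aleph_0}$. At stage
$\alpha$, choose $c_\alpha\in C$ which no member of $H_\alpha$ maps into
$\{a_\beta:\beta<\alpha\}$. Then choose $a_\alpha\in C$ different from the
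earlier $a_\beta$, and from all $h(c_\beta)$ with $\beta\le\alpha$ and
$h\in H_\beta$. Each time fewer than $2^{\aleph_0}$ points are excluded.
Let $A=\{a_\alpha:\alpha<2^{\aleph_0}\}$.]

Let $\{W_n:n<\omega\}$ be a base of $Q$ consisting of non-empty proper open
sets. Let $D_n$ be the boundary of $W_n$; it is non-empty as $Q$ is
connected. Put
\begin{align*}
Z&=\{(t,x)\in Q\times{}^\omega C:x(n)\in A\text{ whenever }t\notin D_n\},\\
X&=\{(t,x)\in Z:x(n)\notin A\text{ whenever }t\in D_n\}.
\end{align*}
We say that $(t,x)$ \emph{lies over} $D_n$ when $t\in D_n$. Give $A$ the
discrete metric and $Q$ a metric bounded by $1$. Topologize $Z$ by the
one-to-one map
\[
(t,x)\mapsto\bigl(t,x,\langle[\dist(t,D_n),x(n)]:n<\omega\rangle\bigr)
\in Q\times{}^\omega C\times{}^\omega\Cone(A).
\]
So $(t_i,x_i)\to(t,x)$ iff this holds in $Q\times{}^\omega C$ and, whenever
$t\notin D_n$, we have $x_i(n)=x(n)$ for all large $i$. As in \ref{conv},
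the range of the map is closed. Hence $Z$ is completely metrizable, of
weight $\le2^{\aleph_0}$.

Call a set \emph{basic} when it has the form
\[
N(j,O,a)=\{(t,x)\in Z:t\in W_j,\ x\in O,\ a\subseteq x\},
\]
where $O\subseteq{}^\omega C$ is clopen, $a$ is a finite partial function
from $\omega$ to $A$, $j\in\dom(a)$, and $W_j\cap D_n=\emptyset$ for all
$n\in\dom(a)$. As $W_j\cap D_j=\emptyset$, the description of convergence
shows that the basic sets form a base of open sets for $Z$.
\begin{enumerate}
\item[$(*)_2$] $\ind X=0$.
\end{enumerate}
[Why? $X\ne\emptyset$ as $A\ne C$. A boundary point $(t,x)$ of $N(j,O,a)$
has $t\in D_j$ and $x(j)=a(j)\in A$, so it is not in $X$.]
\begin{enumerate}
\item[$(*)_3$] If $T\subseteq Z\setminus X$ is non-empty and closed in $Z$,
then there are a basic set $N$ meeting $T$, $n<\omega$ and $c\in C$ such
that every $(t,x)\in T\cap N$ has $t\in D_n$ and $x(n)=c$.
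\end{enumerate}
[Why? Suppose not. Then $T$ has no isolated points, since every point of
$Z\setminus X$ lies over some $D_n$. Also, the continuous function
$e_n(t,x)=x(n)$ is non-constant on every non-empty relatively open subset
of $T$ which lies over $D_n$.

Fix a complete metric on $Z$. Choose non-empty relatively open
$P_u\subseteq T$ for $u\in{}^{<\omega}2$, starting with $T$ itself, so that
for $u$ of length $n$:
\begin{enumerate}
\item[(a)] $P_{u0}$ and $P_{u1}$ have diameter $\le2^{-n}$, and their
closures are disjoint subsets of $P_u$;
\item[(b)] each of $P_{u0},P_{u1}$ either lies over $D_n$ or has no point
over $D_n$;
\item[(c)] if $m<n$ and $P_u$ lies over $D_m$, then
$e_m[P_{u0}]\cap e_m[P_{u1}]=\emptyset$.
\end{enumerate}
Clause (a) is possible as there are no isolated points. We get (b) by
shrinking, since the set of points not over $D_n$ is open. For (c), treat
the relevant $m$ one at a time: pick a point in each of the two sets, with
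different values of $e_m$, and shrink the sets around these points.

The scheme defines a Cantor set $\Gamma\subseteq T$. If $u$ has length
$m+1$ and $P_u$ lies over $D_m$, then by (c) the function $e_m$ is
one-to-one on the clopen subset $\Gamma\cap P_u$ of $\Gamma$. By $(*)_1$,
some $z\in\Gamma$ is sent into $A$ by none of these countably many maps. By
(b), this means that $e_m(z)\notin A$ whenever $z$ lies over $D_m$. So
$z\in X$, a contradiction.]
\begin{enumerate}
\item[$(*)_4$] If $T\subseteq Z\setminus X$ is closed in $Z$, then there is
$F_T:[A]^{<\aleph_0}\to[C]^{\le\aleph_0}$ such that for every $(t,x)\in T$
there are a finite $s\subseteq\omega$ and $n\notin s$ with
$x[s]\subseteq A$ and $x(n)\in F_T(x[s])$.
\end{enumerate}
[Why? Let $T_0=T$, and take intersections at limit stages. While
$T_\gamma\ne\emptyset$, apply $(*)_3$ to it to get
$N_\gamma=N(j_\gamma,O_\gamma,a_\gamma)$, $n_\gamma$ and $c_\gamma$, and
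let $T_{\gamma+1}=T_\gamma\setminus N_\gamma$. The sets $N_\gamma$ are
pairwise distinct, and the process ends with the empty set. Let
\[
F_T(u)=\{c_\gamma:\text{the range of }a_\gamma\text{ is included in }u\}.
\]
This set is countable, as there are only countably many triples $(j,O,a)$
with the range of $a$ included in $u$. Any $(t,x)\in T$ is in
$T_\gamma\cap N_\gamma$ for some $\gamma$. Take $s=\dom(a_\gamma)$ and
$n=n_\gamma$. Then $x(n)=c_\gamma\in F_T(x[s])$, and $n\notin s$ because
$t\in W_{j_\gamma}\cap D_n$.]

Now let $G\supseteq X$ be a $G_\delta$ subset of $Z$. Write
$Z\setminus G=\bigcup_iT^i$ with each $T^i$ closed, and let
$F(u)=A\cap\bigcup_iF_{T^i}(u)$. By $\Fr(2^{\aleph_0})$ there is a
one-to-one $x\in{}^\omega A$ whose range is free for $F$. By $(*)_4$, no
point $(t,x)$ with $t\in Q$ belongs to any $T^i$. So $t\mapsto(t,x)$ embeds
$Q$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
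Part (1) is \ref{nocube}. Part (2) follows from part (1), \ref{cube} and
\ref{lav}.

For part (3), first assume $\UC_Q$. By part (1), $\Fr(\lambda)$ holds for
some $\lambda$. It also holds in $L$: for $F\in L$, the existence of an
infinite free set says that the tree of finite one-to-one sequences with
free range is ill-founded, and this is absolute. By \ref{erdos},
$\lambda\to(\omega)^{<\omega}_2$ holds in $L$.

Conversely, assume $\kappa\to(\omega)^{<\omega}_2$, so that $\Fr(\kappa)$
holds by \ref{erdos}. Add $\kappa$ Cohen reals. By the c.c.c., for each
$F:[\kappa]^{<\aleph_0}\to[\kappa]^{\le\aleph_0}$ in the extension there is
such a function $F'$ in the ground model with $F(u)\subseteq F'(u)$ for all
$u$. A set which is free for $F'$ is free for $F$. So $\Fr(\kappa)$ still
holds, and now $\kappa\le2^{\aleph_0}$. Hence $\Fr(2^{\aleph_0})$ holds,
and part (2) gives $\UC_Q$.
\end{proof}

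\begin{question}
1) Can the weight $\aleph_\omega$ in Theorem \ref{A}(1) be lowered in ZFC?

\noindent
2) Some compact spaces are covered by neither \ref{smirnov} nor
\ref{nocube}. Does ZFC prove $\UC_K$ for every countable-dimensional
compact metrizable $K$?
\end{question}

\end{document}
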